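\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Question}[Theorem]{Question}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}

\title[Invertible generating pairs and hyperbolic 3--manifolds]{On invertible generating pairs and the Heegaard genus of hyperbolic 3--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A generating pair of a group is invertible if some automorphism inverts both generators. Boileau and Weidmann proved that a closed graph manifold has Heegaard genus two exactly when its fundamental group has such a pair. We prove this equivalence for closed hyperbolic 3--manifolds whose diameter modulo the thin part exceeds a universal constant. For arbitrary closed orientable 3--manifolds we prove it up to a bounded error: if the fundamental group is 2--generated, then the Heegaard genus is universally bounded. Neither result assumes a lower bound on the injectivity radius.
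\end{abstract}

\maketitle

\section{Introduction}

All 3--manifolds in this paper are orientable. Let $M$ be a closed 3--manifold whose fundamental group is generated by $a$ and $b$. An automorphism sending $a$ to $a^{-1}$ and $b$ to $b^{-1}$ is an \emph{inversion}, and the pair $(a,b)$ is \emph{invertible} if there is one. The pair is \emph{geometric} if it comes from a free basis for one of the handlebodies of a genus two Heegaard splitting. Such a pair is inverted by the hyperelliptic involution of the splitting \cite{BH}, up to an inner automorphism, and the resulting inversion is called \emph{hyperelliptic}.

Boileau and Weidmann \cite{BW2} proved that a graph manifold has Heegaard genus two if and only if its fundamental group admits an inversion. Boileau, Jang and Weidmann \cite{BJW} later showed that all inversions of graph manifold groups are hyperelliptic. One would like to drop the hypothesis on $M$.

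\begin{Question}\label{q}
Suppose that $\pi_1(M)$ admits an inversion. Is the Heegaard genus of $M$ at most two? Is the inversion hyperelliptic?
\end{Question}

If $M$ is hyperbolic, then every generating pair is invertible by an observation of J{\o}rgensen \cite[Chapter~5]{Th}. So Question~\ref{q} contains the rank versus genus problem for hyperbolic manifolds of rank two. Li's counterexamples \cite{Li} have larger rank, and in rank two no upper bound for the genus seems to have been known. Our first result provides one.

\begin{Theorem}\label{bounded}
There is a constant $g_0$ such that every closed 3--manifold with 2--generated fundamental group has Heegaard genus at most $g_0$. In particular this holds whenever the fundamental group admits an inversion.
\end{Theorem}

Bachman, Cooper and White \cite{BCW} showed that a closed hyperbolic 3--manifold containing an embedded ball of radius $r$ has genus at least $\frac12\cosh r$. Hence:

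\begin{Corollary}\label{balls}
The radii of embedded balls in closed hyperbolic 3--manifolds with 2--generated fundamental group are universally bounded.
\end{Corollary}

Under a geometric hypothesis we answer both parts of Question~\ref{q}. Fix a Margulis constant. The \emph{reduced length} of a path in a hyperbolic manifold is the length of its intersection with the thick part. This defines the \emph{reduced distance} and the \emph{reduced diameter}.

\begin{Theorem}\label{main}
There is a constant $D$ with the following property. A closed hyperbolic 3--manifold $M$ of reduced diameter at least $D$ has Heegaard genus two if and only if $\pi_1(M)$ admits an inversion. Moreover every generating pair of $\pi_1(M)$ is geometric, so that every inversion is hyperelliptic.
\end{Theorem}

\begin{Corollary}\label{links}
Let $L\subset S^3$ be a link whose group is generated by three meridians. If the 2--fold branched cover of $L$ is hyperbolic of reduced diameter at least $D$, then $L$ is a 3--bridge link.
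\end{Corollary}

The earlier results for hyperbolic manifolds that we know of need an assumption on short geodesics or on arithmeticity. Agol showed that for each $\epsilon>0$ all but finitely many manifolds of rank two and injectivity radius at least $\epsilon$ have genus two (unpublished, see \cite{So1}). This is a special case of Theorem~\ref{main}. Biringer and Souto \cite[Corollary~14.10]{BS} bound the genus in terms of the rank and the injectivity radius. Zevenbergen \cite{Ze} shows that rank and genus agree for all but finitely many closed arithmetic manifolds of each rank, and records as open whether the genus is bounded by a function of the rank alone. Theorem~\ref{bounded} settles that problem in rank two.

We do not answer Question~\ref{q} in full. In particular it remains open for hyperbolic manifolds of reduced diameter less than $D$, where we obtain only the bound $g_0$. Our constants are not effective, and we prove nothing about higher rank. The Seifert manifolds of Boileau and Zieschang \cite{BZ} show that $g_0\ge3$.

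The idea of the proofs is to branch $M$ along a few closed geodesics. The generating pair then lifts to a free subgroup of a negatively curved manifold. The convex core of this subgroup must reach the branch locus, since otherwise $\pi_1(M)$ would be free. By moving the branch locus we make the core cover all of $M$ except for a bounded volume.

Several ingredients have precedents. Branching along geodesics to control convex hulls goes back to Canary \cite{Ca1} and underlies shrinkwrapping \cite{CG}. Leininger and Reid \cite[Appendix]{FK} observed that a spine of rank two becomes free in the complement of a suitable link. Minimal carrier graphs are due to White \cite{Wh} and Souto \cite{So2}, and we use sweepouts by harmonic maps as in Hass, Thompson and Thurston \cite{HTT}.

\section{Preliminaries}

Unless stated otherwise, $M$ is a closed hyperbolic 3--manifold and $(a,b)$ generates $\pi_1(M)$. The words \emph{universal} and \emph{bounded} refer to constants that depend neither on $M$ nor on the pair. Closed geodesics are primitive and unoriented. An \emph{embedded ball} is an isometrically embedded ball of $\HH^3$. We write $\Fr E$ for the frontier of a set $E$, and $\Per(E)$ for its perimeter, the total variation of its indicator function.

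Let $M_0$ be the thick part of $M$. Its complement is a disjoint union of open round \emph{tubes} about closed geodesics. The \emph{depth} of a point is its distance from $M_0$, and $M_t$ is the set of points of depth at most $t$. On $M_t$ the injectivity radius is at least a universal constant $\mu(t)\in(0,1)$.

We call a set $S\subset M$ \emph{small} if for every $t$ the set $S\cap M_t$ can be covered by $j(t)$ balls of radius one, where $j$ is a universal function. A connected small set has bounded reduced diameter, because it is covered by $j(0)$ unit balls and by disjoint tubes.

For a compact connected 3--manifold $Z$ we cap off any boundary spheres, and let $\genus(Z)$ be the least genus of a splitting into a handlebody and a compression body. Attaching a 2--handle does not increase this number. By Haken's lemma \cite{CaG}, neither does cutting along a disc and passing to a component.

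\begin{Lemma}\label{complexity}
Let $S$ be a compact small set, each of whose components meets $M_0$. Then $S$ lies in the interior of a compact submanifold whose components have bounded genus.
\end{Lemma}

\begin{proof}
From each tube of radius at least two remove the points of depth greater than one. What remains of $M$ lies in $M_2$ and has bounded geometry, also along its boundary. As in the argument of J{\o}rgensen and Thurston \cite[Chapter~5]{Th}, it can be triangulated so that simplices have diameter at most one and each unit ball meets a bounded number of them.

Let $P$ be the union of the simplices that meet $S$. Their number is bounded. If a removed solid torus meets $S$, then its boundary meets $P$. We add these solid tori to $P$. Each requires a bounded number of cells to complete its boundary torus, followed by a meridian disc and a 3--cell. So a regular neighbourhood of the result has a handle decomposition with a bounded number of handles.
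\end{proof}

A \emph{carrier graph} is a map to $M$ from a finite connected graph of rank two which sends some free basis to $(a,b)$, up to conjugacy. By the Arzel\`a--Ascoli theorem there is one of least length. We fix it, and write $\G$ both for the graph and for its image. We may assume that all vertices have valence at least three, so that there are at most three edges, and these map to geodesic segments. The next lemma is a version of the chain lemma of \cite{So2}.

\begin{Lemma}\label{carrier}
The set $\G$ is small.
\end{Lemma}

\begin{proof}
Let $T$ be the universal cover of $\G$, mapped equivariantly to $\HH^3$. For $1\ne\gamma\in\pi_1(M)$ let $W(\gamma)$ consist of the axis of $\gamma$ and the points moved at most a distance one by some non-trivial power of $\gamma$. This set is convex.

We construct subgraphs $\G_0\subset\G_1\subset\cdots$, starting with the vertex set and adding one edge at a time, and universal constants $c_i\ge1$. As long as $\G_i\neq\G$, each component $Z$ of the preimage of $\G_i$ in $T$ will map into the $c_i$--neighbourhood $W_Z^+$ of an equivariantly chosen set $W_Z$. If the stabilizer of $Z$ is trivial, then $W_Z$ is a point. Otherwise the stabilizer is cyclic and $W_Z=W(\gamma)$, where $\gamma$ is the image of a generator and has translation length at most $c_i$. Here $\gamma\ne1$ because $\pi_1(M)$ is not cyclic.

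Consider an edge of $T$ that does not lie over $\G_i$. Its \emph{free part} is the segment outside the two sets $W_Z^+$ at its ends. We claim that some free part has length at most a constant $L=L(c_i)$. Suppose not, with $L$ large. Let $e\ne e'$ be such edges issuing from the same $Z$, and let $x\in e$ and $x'\in e'$ be the points at distance $c_i+10$ from $W_Z$. Then $d(x,x')>1$. If $e'$ is a translate of $e$ under the stabilizer of $Z$, this follows from the definition of $W_Z$. If not, and if $d(x,x')\le 1$, then we could replace the initial segment of $e'$, of length at least ten, by the segment $[x,x']$. This edge slide would give a shorter carrier graph.

Geodesics leaving a convex set diverge exponentially. Hence the geodesic joining the midpoints of the free parts of $e$ and $e'$ passes within a distance $c'=c'(c_i)$ of both $x$ and $x'$. Along any line in $T$, successive midpoints are therefore far apart and have Gromov products bounded in terms of $c_i$. For large $L$ such a sequence is unbounded in $\HH^3$. It follows that $\pi_1(\G)\to\pi_1(M)$ is injective, which is absurd. This proves the claim.

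We add an edge with short free part to $\G_i$. If it is attached to a tree and joins it to another component, we keep the set $W_Z$ of the other component. If it closes a loop in a tree, then the loop has bounded length, and so lies a bounded distance from the corresponding set $W(\gamma)$. In all other cases we have exhausted $\G$.

Thus each edge lies in a bounded neighbourhood of at most two sets $W_Z$. Each $W_Z$ projects into a bounded neighbourhood of a point, or lies in a bounded neighbourhood of a lifted tube. Fix $t$. A tube of radius at most $t+1$ has bounded diameter. For a larger tube, the part of the neighbourhood that lies over $M_t$ is contained in a shell of bounded thickness and inner radius at least one. A geodesic meets such a shell in at most two segments of bounded length.
\end{proof}

\section{Branched covers}

An \emph{obstacle} is a finite set $\LL$ of closed geodesics at distance greater than two from $\G$. We write $O=O(\LL)$ for the closed 1--neighbourhood of their union. In this section we construct negatively curved covers branched along obstacles, following Gromov and Thurston \cite{GT} and Canary \cite{Ca1}. We then show that regions with free image in such a cover do not contribute to the Heegaard genus.

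\begin{Lemma}\label{cover}
Let $S$ be a compact connected polyhedron mapped to $M\setminus O$, and let $\beta=\dim H_1(S;\Z/2)$. Suppose that $|\LL|\ge\beta+3$. Then there is a 2--fold cover $\pi\colon M'\to M$, branched along a link $\Lambda$, such that:
\begin{enumerate}
\item $\Lambda$ is a small perturbation of all but at most $\beta+2$ members of $\LL$;
\item $S$ lifts to $M'$;
\item $M'$ has a metric of curvature at most $-1/2$, for which $\pi$ is 3--Lipschitz and is a local isometry over the complement of the $1/2$--neighbourhood of $\LL$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We first remove the crossings of $\LL$. Near a crossing we separate the strands by small isometries, cut off in a spherical shell where the strands are already disjoint. In this shell we push the metric forward near each strand and interpolate. The new metric is $C^\infty$--close to the old one and is hyperbolic near the resulting link $L$, which is geodesic.

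The group $H^1(M\setminus L;\Z/2)$ has dimension at least $|\LL|$. Vanishing on $S$ imposes at most $\beta$ conditions. The classes vanishing on all meridians come from $H^1(M;\Z/2)$, which has dimension at most two. So the classes vanishing on $S$ map onto a subspace of $(\Z/2)^{\LL}$ of dimension at least $|\LL|-\beta-2$. One of them is therefore non-zero on at least that many meridians, and it defines $M'$.

In a tube of small radius $2\delta$ about a component of $\Lambda$ the lifted metric is
\[
dr^2+f(r)^2d\theta^2+\cosh^2r\,dz^2,\qquad \theta\in\mathbb R/4\pi\Z,
\]
with $f=\sinh$. Let $\psi$ be the solution of $\psi''=\frac34\psi$ tangent to $\sinh$ at $\delta$. Then $\psi<\sinh$ on $[0,\delta)$. On $[0,\delta]$ we replace $f$ by $\max(\frac12\sinh,\psi)$, smoothed so that $f''\ge f/2$. The metric becomes smooth along the core. Its curvature operator is diagonal, with entries $-f''/f$, $-1$ and $-(f'/f)\tanh r$. Convexity gives $f'/f\ge1/r$, so all three are at most $-1/2$. Finally $f\ge\frac12\sinh$ gives the Lipschitz bound.
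\end{proof}

By geometrization $M'$ is hyperbolic, although not in this metric. We say that a compact submanifold $Q\subset M$ has \emph{free image} if for each component $Q'$ of $\pi^{-1}(Q)$ the image of $\pi_1(Q')$ in $\pi_1(M')$ is free. Since $\pi_1(M')$ is torsion-free, it suffices that these images be virtually free \cite{St}.

\begin{Proposition}\label{compress}
Let $Q\subset M$ have free image, and let $\partial Q$ be disjoint from $\Lambda$. Then the following hold:
\begin{enumerate}
\item $\genus(M)\le\genus(Z)$ for some component $Z$ of $\overline{M\setminus Q}$;
\item $Q$ contains at most $\kappa(\partial Q)$ components of $\Lambda$, where $\kappa(\partial Q)$ depends only on the topological type of $\partial Q$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Suppose that some component of $\pi^{-1}(\partial Q)$ is not $\pi_1$--injective in $M'$. By the equivariant loop theorem \cite{MY} there is a disc $\Delta\subset M$ with $\Delta\cap\partial Q=\partial\Delta$, meeting $\Lambda$ transversally at most once, whose preimage consists of compressing discs for $\pi^{-1}(\partial Q)$. If $\Delta\subset Q$ we cut $Q$ along $\Delta$. Otherwise we add a neighbourhood of $\Delta$ to $Q$. Upstairs, cutting replaces the images of fundamental groups by subgroups, and attaching 2--handles leaves them unchanged. So $Q$ still has free image, and we can repeat. Each step compresses $\pi^{-1}(\partial Q)$ along an essential curve. The process therefore stops after a number of steps that is bounded in terms of the original surface $\partial Q$.

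At the end every component of $\pi^{-1}(\partial Q)$ is $\pi_1$--injective and has free image, so it is a sphere. The manifold $M'$ is irreducible and its fundamental group is not free. Hence every component of $\pi^{-1}(Q)$ is a punctured 3--sphere. It follows that $\partial Q$ consists of spheres and that the components of $Q$ have finite fundamental groups.

As $M$ is irreducible, one of the pieces into which $\partial Q$ cuts it is a punctured copy of $M$. This piece is not in $Q$. It was thus obtained from a component of the original complement by cutting along discs and attaching 2--handles. This proves (1).

Each step removes from $Q$ a part of at most one component of $\Lambda$. By Smith theory, each final component of $Q$ contains at most one whole component of $\Lambda$. The number of steps and the number of final components are bounded in terms of the original $\partial Q$. This proves (2).
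\end{proof}

\section{Convex handlebodies}

In this section we associate to an obstacle a convex handlebody with bounded boundary area, and we compare the handlebodies of different obstacles. A subset of a negatively curved manifold is called \emph{convex} if its preimage in the universal cover is convex.

A \emph{development} for the obstacle $\LL$ is a map $p\colon N\to M$ with the following properties.
\begin{itemize}
\item $N$ is an open handlebody of genus two with a complete metric. Its curvature is bounded below and is at most $-1/2$, and it has a compact convex deformation retract.
\item The map $p$ is open and 3--Lipschitz. It is a local isometry over the complement of the $1/2$--neighbourhood of $\LL$.
\item The map $\G\to M$ lifts to a homotopy equivalence $\G\to N$. We denote the lift by $\widetilde\G$.
\end{itemize}

Here is the main example. Apply Lemma~\ref{cover} with $S=\G$, or with a submanifold $S\supset\G$, and suppose that $|\LL|\ge\beta+7$. For $S=\G$ nine geodesics suffice. Then $\Lambda$ has at least five components, so $\dim H_1(M';\Z/2)\ge4$ by the Smith inequality. Let $H\le\pi_1(M')$ be the subgroup carried by a lift of $\G$.

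By Shalen and Wagreich \cite[Proposition~1.1]{SW}, a 2--generated subgroup of a closed 3--manifold group whose mod 2 homology has dimension at least four has infinite index. By Jaco and Shalen \cite[Theorem~VI.4.1]{JS}, a 2--generated subgroup of infinite index in a closed hyperbolic 3--manifold group is free. Since $H$ surjects onto $\pi_1(M)$, it is free of rank two. It is not a virtual fibre group, so it is quasiconvex by the tameness and covering theorems \cite{Ag,CG,Ca2}. Thus the cover $N$ of $M'$ corresponding to $H$, with its projection to $M$, is a development. We call such developments \emph{standard}.

We need the following theorem of Labourie \cite[Th\'eor\`emes A and C]{La}, in the form given by Smith \cite[Theorem~1.2.2]{Sm} and rescaled. Let $X$ be a Cartan--Hadamard 3--manifold whose curvature is bounded below and at most $-1/2$. Let $\Omega\subset\partial_\infty X$ be a connected open set that omits at least three points. Then there is a unique locally strictly convex immersion $\Omega\to X$ of constant extrinsic curvature $1/4$, complete for the sum of its first and third fundamental forms, whose outer normal ray at each $\xi\in\Omega$ ends at $\xi$.

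\begin{Proposition}\label{core}
Every development contains a compact convex handlebody $C$, which is a deformation retract of $N$ and has a smooth boundary $F$, such that:
\begin{enumerate}
\item $F$ has area at most $16\pi$, so that $p|_F$ has area at most $A=144\pi$;
\item outside $C$, the distance function from $C$ has Laplacian at least one;
\item $\widetilde\G\subset C$;
\item $p(F)\setminus O$ is small;
\item $p$ is not a local isometry on any neighbourhood of $C$;
\item if $O\subset M_s$, then some path in $p(C)\cap M_{s+1}$ joins $\G$ to $O$.
\end{enumerate}
None of the constants depends on $\LL$.
\end{Proposition}

\begin{proof}
Apply the theorem to the domain of discontinuity $\Omega$ of $\pi_1(N)$, the complement of a Cantor set. By uniqueness the solution is equivariant. So it gives an immersion of the closed genus two surface $F=\Omega/\pi_1(N)$ in $N$. We first show that this is an embedding.

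The outer normal flow $\Psi\colon F\times[0,\infty)\to N$ is a proper local diffeomorphism. Over the complement of a large compact convex set it is a covering. Its degree is one, since $\Psi(\cdot,t)$ tends to the identity map of the ideal boundary. Hence $\Psi$ is injective on $F\times[t,\infty)$ for large $t$. Let $t_0$ be the infimum of such $t$.

For $t>t_0$ the complement $C_t$ of $\Psi(F\times(t,\infty))$ is a compact convex deformation retract. So $C_{t_0}=\bigcap_{t>t_0}C_t$ is connected and is not a point. If $\Psi$ were not injective on $F\times[t_0,\infty)$, then two sheets of $\Psi(F\times\{t_0\})$ would touch with opposite normals. By strict convexity the point of contact would be isolated in $C_{t_0}$, which is impossible. Injectivity is an open condition on $t$, so $t_0=0$. We put $C=C_0$.

(1) By the Gauss equation $F$ has intrinsic curvature at most $-1/4$. Now apply the Gauss--Bonnet theorem.

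(2) The sum $\tau$ of the principal curvatures of the parallel surfaces satisfies $\tau(0)\ge1$ and $\tau'\ge1-\tau^2$.

(3) Otherwise let $d>0$ be the largest distance from a point of $\widetilde\G$ to $C$. Projection to the $(d-\delta)$--neighbourhood of $C$ shortens $\widetilde\G$. For small $\delta$ the graph stays in the region where $p$ is a local isometry. This contradicts the minimality of $\G$.

(4) Fix $t$ and put $\delta=\mu(t)/4$. By Lemma~\ref{carrier} it suffices to consider points $x\in F$ such that $p(x)$ lies in $M_t\setminus O$ at distance greater than one from $\G$. For such a point $B(x,\delta)$ is an embedded hyperbolic ball, and $C\cap B(x,\delta)$ is a convex cell disjoint from $\widetilde\G$. If this cell contained an essential loop of $F$, then the loop theorem would give a meridian disc of $C$ disjoint from $\widetilde\G$. This is impossible, since $\widetilde\G$ carries $\pi_1(C)$. So the injectivity radius of $F$ at $x$ is at least $\delta/2$. As $F$ has negative curvature and bounded area, a bounded number of intrinsic $\delta$--discs cover all such points $x$.

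(5) Let $C'\subset N$ be a compact, connected, locally convex set that contains $\widetilde\G$, and suppose that $p$ is a local isometry near $C'$. Every non-trivial element of $\pi_1(C')$ is represented by a geodesic loop, and this maps to a geodesic loop in $M$. So $\pi_1(C')\to\pi_1(M)$ is injective. It is also surjective, and it factors through the free group $\pi_1(N)$. Then $\pi_1(M)$ is free, a contradiction. Now take $C'=C$.

(6) Choose $s'\in(s,s+1)$ generic, so that the preimage of $\partial M_{s'}$ is a surface transverse to $F$. It cuts $C$ into \emph{shallow} pieces, which lie over $M_{s'}$, and \emph{deep} pieces. Let $C'$ be the union of the shallow pieces that meet $\widetilde\G$ and the deep pieces adjacent to them. Then $C'$ is connected and contains $\widetilde\G$. Near each of its points it agrees with $C$ or with the intersection of $C$ and the preimage of a convex tube, so it is locally convex. By the argument for (5), it meets $p^{-1}(O)$, necessarily in a shallow piece.
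\end{proof}

We call $C$ the \emph{core} of the development and $K=p(C)$ its \emph{shadow}. Since $p$ is open, we have $\Fr K\subset p(F)$ and $\Per(K)\le A$. In the rest of this section all developments are standard. Let $n(x)$ be the number of preimages of $x$ in $C$, counted with multiplicity. The function $n$ is locally constant off $p(F)$.

\begin{Lemma}\label{sweep}
There is a universal constant $\rho_0$ such that no shadow contains an embedded ball of radius $\rho_0$.
\end{Lemma}

\begin{proof}
For each conformal structure on $F$ there is a unique harmonic map homotopic to $u_1=p|_F$. It depends smoothly on the structure \cite{EL} and has area at most $4\pi$ \cite{HTT}. Energy bounds area and is convex along geodesic homotopies.

In the induced conformal structure of $F$, the map $u_1$ has energy at most $A$. Let $u_0$ be obtained by collapsing $F$ to a wedge of two circles in $C$ and composing with $p$. We may take the collapse to be constant outside two annuli about meridians. In a conformal structure for which these annuli have large modulus, $u_0$ has energy at most one. Join $u_0$ and $u_1$ by geodesic homotopies to the harmonic maps for these two structures, and join the harmonic maps by varying the structure. We obtain a Lipschitz homotopy $u_t$ through maps of area at most $A$.

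Let $n_t\colon M\to\Z$ be the degree function of the chain swept out up to time $t$. It is $L^1$--continuous in $t$ and has total variation at most $A$, and $n_0=0$. The handlebody $C$ gives a second homotopy from $u_0$ to $u_1$, with degree function $n$. Every map $F\times S^1\to M$ has degree zero, so $n_1=n$.

If $K$ contains an embedded ball $B$, then at some time the set $\{n_t\ne0\}$ fills exactly half the volume of $B$. Its perimeter in $B$ is then at least the area of an equatorial disc, see \cite{BCW}. This bounds the radius of $B$.
\end{proof}

The next two lemmas say that moving the obstacle far away loses little of the shadow and gains a lot.

\begin{Lemma}\label{loss}
Let $K$ and $K'$ be shadows for obstacles $\LL$ and $\LL'$. If $K$ is disjoint from $O(\LL')$, then $\vol(K\setminus K')\le A$.
\end{Lemma}

\begin{proof}
The map $p\colon C\to M$ avoids $O(\LL')$, and $\pi_1(C)$ is carried by $\widetilde\G$. So this map lifts to the development $N'$ of $\LL'$. The number of preimages under the lift is a function $m\ge0$ on $N'$ with compact support and total variation at most $A$. Let $d$ be the distance from the core $C'\subset N'$. Proposition~\ref{core}(2) and the divergence theorem give
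\[
\int_{N'\setminus C'}m\le\int_{N'\setminus C'}m\,\Delta d\le A,
\]
as the flux through $\partial C'$ has the favourable sign. Each point of $K\setminus K'$ has a preimage in $N'\setminus C'$ at which $m\ge1$.
\end{proof}

\begin{Lemma}\label{gain}
Given $s$, $k$ and $r$, there is $R=R(s,k,r)\ge2$ with the following property. Let $K\supset\G$ be a closed set, and let $K'$ be a shadow for an obstacle with $O\subset M_s$ and $d(O,K)\ge R$. Then $K'\setminus K$ contains $k$ disjoint metric balls of radius $r$ with centres in $M_0$.
\end{Lemma}

\begin{proof}
Put $r'=r+s+1$. Along the path of Proposition~\ref{core}(6), the distance to $O$ takes all values in $[0,R]$. For $i=1,\dots,q$ choose a point $x_i$ of the path at distance $i(2r'+3)$ from $O$, where $(q+1)(2r'+3)\le R$. The balls $B(x_i,r')$ lie in $M_{s+1+r'}$ and miss both $O$ and $K$, and no unit ball meets two of them. By Proposition~\ref{core}(4), the number of them that meet $\Fr K'$ is bounded in terms of $s$ and $r$. The others lie in $K'$, and each contains a ball of radius $r$ with centre in $M_0$. Take $q$ large.
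\end{proof}

\section{Manifolds with 2--generated fundamental group}

This section proves Theorem~\ref{bounded}. We begin with two ways of finding closed geodesics, both valid in any closed hyperbolic 3--manifold.

\begin{Lemma}\label{long}
There are universal constants $\eta\in(0,1)$ and $c_0$ such that the following holds. If $E\subset M$ has positive volume and $\Per(E)\le\eta\vol(E)$, then the $c_0$--neighbourhood of $E$ contains infinitely many closed geodesics.
\end{Lemma}

\begin{proof}
Choose $\ell$ so large that all broken geodesics in $\HH^3$ with sides of length at least $\ell-3$ and angles at least $\pi/7$ are uniform quasigeodesics. Put $\eta=1/(4\ell)$. Let $P(x,S)$ be the proportion of the $\ell$--ball about a lift of $x$ that projects into $S$. The invariance of the Liouville measure gives
\[
\int_SP(x,S')\,dx=\int_{S'}P(x,S)\,dx
\qquad\text{and}\qquad
\int_EP(x,M\setminus E)\,dx\le\ell\Per(E).
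\]
Writing $e(S)=\int_SP(x,S)\,dx$, we get $e(E)\ge\frac34\vol(E)$.

Put $E_0=E$ and $E_{i+1}=\{x\in E_i:P(x,E_i)\ge1/4\}$. By symmetry,
\[
e(E_i)-e(E_{i+1})\le\tfrac12\vol(E_i\setminus E_{i+1}).
\]
So $E_*=\bigcap E_i$ has $e(E_*)>0$, and $P(x,E_*)\ge1/4$ for all $x\in E_*$.

Consider oriented geodesic segments with both ends in $E_*$ and with length in $[\ell-2,\ell]$. The concentric ball of radius $\ell-2$ takes up less than $0.02$ of an $\ell$--ball, and a cone of half-angle $\pi/6$ takes up less than $0.07$. Hence every such segment has two successors, starting at its endpoint, such that the three segments make angles at least $\pi/6$ with each other.

Replace the segments by a sufficiently dense finite subset. We obtain a finite directed graph in which each vertex has two successors. Its directed paths give uniform quasigeodesics near $E$, and two paths that choose different successors diverge. In a terminal strongly connected component there are two cycles through a common vertex that leave it by different edges. They define elements $\alpha,\beta\in\pi_1(M)$ with different axes. The axes of the elements $\alpha^i\beta$, for $i\ge1$, are distinct and meet a fixed compact set. So they project to infinitely many closed geodesics, all within a bounded distance of $E$.
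\end{proof}

\begin{Lemma}\label{short}
For every $\rho$ there is $r(\rho)$ such that, for each $y\in M_0$, the ball $B(y,r(\rho))$ contains either an embedded ball of radius $\rho$ or infinitely many closed geodesics.
\end{Lemma}

\begin{proof}
Take counterexamples with radii tending to infinity, and pass to a geometric limit $\HH^3/\Gamma$ based at $y$. If $\Gamma$ is elementary, then the limit contains embedded balls of every radius. Otherwise $\Gamma$ contains a Schottky group of rank two. It is a limit of Schottky subgroups of the approximating groups, whose convex cores map into balls of a fixed radius about $y$. Either case contradicts the choice of the sequence.
\end{proof}

We now fix $r_0=r(\rho_0)$, $s_0=4/\eta$ and $s=\max(s_0+c_0,r_0)+1$. We call a set $K$ \emph{admissible} if $K=\G$, or if $K$ is the shadow of a standard development whose obstacle lies in a ball $B(y,r_0)$ with $y\in M_0$. In the second case $O$ is small, and hence so is $p(F)$. Thus an admissible set has small frontier and perimeter at most $A$.

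\begin{Lemma}\label{remote}
For every $R\ge2$ there is $V(R)$ such that the following holds. If $K$ is admissible and $\vol(M\setminus K)\ge V(R)$, then there is an obstacle of nine geodesics with $O\subset M_s$ and $d(O,K)\ge R$.
\end{Lemma}

\begin{proof}
Put $U=M\setminus K$ and $v=\vol(U)$. By the coarea formula there is $t\in(0,s_0)$ such that $U\cap\partial M_t$ has area at most $v/s_0$. In a tube, the distance from the core geodesic has Laplacian at least two. Hence
\[
\vol(U\setminus M_t)\le\tfrac12(A+v/s_0).
\]
Since $\Fr K$ is small, the points of $U\cap M_t$ within $R+c_0+1$ of $K$ lie in a collection of balls whose number and radii are bounded in terms of $R$. Let $E$ be $U\cap M_t$ with these balls removed. If $v$ is large in terms of $R$, then $\vol(E)\ge v/2$ and $\Per(E)\le2v/s_0\le\eta\vol(E)$. Now apply Lemma~\ref{long}.
\end{proof}

\begin{Proposition}\label{most}
There is an admissible set $K$ for which $\vol(M\setminus K)$ is universally bounded.
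\end{Proposition}

\begin{proof}
Choose $K$ whose volume is within one of the supremum over all admissible sets. Choose $k$ such that $k$ embedded balls of radius $\mu(0)$ have total volume greater than $A+1$. Put
\[
R=R(s,k,\mu(0))\qquad\text{and}\qquad R'=R(s,1,R+r_0+1).
\]
We claim that $\vol(M\setminus K)<V(R')$.

Otherwise Lemmas~\ref{remote} and~\ref{gain} give a shadow $K'$, not necessarily admissible, and a point $y\in M_0$ with $B(y,R+r_0+1)\subset K'\setminus K$. By Lemma~\ref{sweep}, the ball $B(y,r_0)$ contains no embedded ball of radius $\rho_0$. By Lemma~\ref{short} it contains nine closed geodesics. They form an obstacle with $O\subset M_s$ and $d(O,K)\ge R$, and the corresponding shadow $K''$ is admissible.

Lemma~\ref{gain} gives $\vol(K''\setminus K)>A+1$. Lemma~\ref{loss} gives $\vol(K\setminus K'')\le A$, and this is trivially true if $K=\G$. So $\vol(K'')>\vol(K)+1$, contrary to the choice of $K$.
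\end{proof}

\begin{proof}[Proof of Theorem~\ref{bounded}]
Suppose first that $M$ is hyperbolic, and let $K$ be given by Proposition~\ref{most}. The closure of $M\setminus K$ is small. Indeed, each of its points in $M_t$ is either within $\mu(t)$ of the small set $\Fr K$, or is the centre of an embedded $\mu(t)$--ball in $M\setminus K$. If $K=\G$, then $M$ itself is small and Lemma~\ref{complexity} bounds its genus.

Otherwise $K=p(C)$, with obstacle in $B(y,r_0)$. The set
\[
S=\overline{M\setminus K}\ \cup\ p(F)\ \cup\ \overline{B(y,r_0+1)}
\]
is small. The union of the first two sets is connected, and $p(F)$ does not lie in a tube because it carries $\pi_1(M)$. So each component of $S$ meets $M_0$. Let $Z\supset S$ be given by Lemma~\ref{complexity}, and put $Q=\overline{M\setminus Z}$.

Let $Q'$ be a component of $\pi^{-1}(Q)$. Since $Q\subset K$, after applying the deck involution we may assume that some component of the preimage of $Q'$ in $N$ meets $C$. This component misses $F$, so it lies in $C$ and is compact. Hence a subgroup of finite index in $\pi_1(Q')$ maps into a conjugate of the free group $H$. Thus $Q$ has free image, and Proposition~\ref{compress}(1) bounds the genus of $M$.

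Now let $M$ be any closed 3--manifold with 2--generated fundamental group. If $M$ is reducible, then by Grushko's theorem and geometrization it is a connected sum of at most two manifolds of genus one. Seifert manifolds with 2--generated fundamental group have base orbifolds of bounded complexity (see \cite{BW2}), and so have bounded genus. Sol manifolds have genus at most three.

There remains the case of a non-trivial JSJ--decomposition. Here we use the classification of Boileau and Weidmann \cite[Theorem~1]{BW1}, whose fourth case was excluded by Millichap and Worden \cite{MW}. It says that $M$ has genus two or is the union of two pieces along a torus. In the latter case each piece is a Seifert manifold over a disc or a M\"obius band with at most two cone points, or a one-cusped hyperbolic manifold with 2--generated fundamental group. The Seifert pieces have bounded genus. A hyperbolic piece has closed hyperbolic Dehn fillings of the same Heegaard genus as the piece itself \cite{MR,RS}. These fillings have 2--generated fundamental groups, so this genus is bounded by the first part of the proof. Amalgamating splittings of the two pieces bounds the genus of $M$.
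\end{proof}

\section{Hyperbolic manifolds of large reduced diameter}

In this section we prove Theorem~\ref{main}. We say that a connected subset of a manifold is \emph{non-elementary} if the image of its fundamental group is not cyclic. Recall that a torus in a closed hyperbolic 3--manifold bounds a solid torus or a region contained in a ball.

\begin{Lemma}\label{side}
Let a surface $\Sigma$ of genus two separate a closed hyperbolic 3--manifold into non-elementary parts $X$ and $Y$. If $\Sigma$ is compressible in $X$, then $X$ is a handlebody.
\end{Lemma}

\begin{proof}
Cutting $X$ along a compressing disc gives one or two pieces, each bounded by a torus. The other side of each torus contains $Y$, so each piece is a solid torus or lies in a ball. If a piece lay in a ball, then $X$ would be elementary.
\end{proof}

By Corollary~\ref{balls} and Lemma~\ref{short} there is a universal constant $r_1$ such that $B(y,r_1)$ contains infinitely many closed geodesics for every $y\in M_0$. Choose a compact connected submanifold $W(y)$ with $B(y,r_1+2)\subset W(y)\subset B(y,r_1+3)$. It is non-elementary.

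We say that $\Lambda$ \emph{blocks} $W=W(y)$ if it avoids $\partial W$ and has more than $\kappa(\partial W)$ components in $W$, and at least three. We can arrange this in Lemma~\ref{cover} by taking enough geodesics in $B(y,r_1)$. The constants of Proposition~\ref{core} are not affected.

\begin{Lemma}\label{block}
Suppose that $\Lambda$ blocks $W$. Then $W$ does not have free image. If the shadow of a standard development with branch locus $\Lambda$ meets $W$, then $p(F)$ meets $W$.
\end{Lemma}

\begin{proof}
The first assertion is Proposition~\ref{compress}(2). If $p(C)$ meets $W$ and $p(F)$ does not, then a component of $p^{-1}(W)$ lies in $C$ and is compact. Then $W$ has free image.
\end{proof}

We shall only use obstacles that lie in at most two of the balls $B(y,r_1)$. For these $p(F)$ is connected and small. So there is a universal bound $D_0$ for the reduced diameters of $p(F)$, of $\G$ and of the sets $W(y)$. Put $D_1=10D_0+10$ and $D=6D_1+D_0$, and assume from now on that $M$ has reduced diameter at least $D$.

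Let $h$ denote the reduced distance from $\G$. Some path starting on $\G$ reaches the level $h=3D_1$. For $i=1,2,3$ let $y_i$ be its first point with $h=iD_1$. As $h$ is constant on tubes, we have $y_i\in M_0$. Put $W_i=W(y_i)$, so that $|h-iD_1|\le D_0$ on $W_i$.

\begin{Proposition}\label{surface}
There is a surface $\Sigma$ of genus two which separates $M$ into parts $X$ and $Y$, with $\G\cup W_1\subset X$ and $W_j\subset Y$ for some $j\in\{2,3\}$. The reduced distance from $\Sigma$ to $W_1\cup W_j$ is greater than $D_0$.
\end{Proposition}

\begin{proof}
Take a standard development with obstacle in $B(y_2,r_1)\cup B(y_3,r_1)$, whose branch locus blocks both $W_2$ and $W_3$. By Proposition~\ref{core}(5) the shadow meets one of these sets, say $W_i$. By Lemma~\ref{block} so does $p(F)$. Hence $|h-iD_1|\le2D_0$ on $p(F)$, and $p(F)$ misses the other set $W_j$. By Lemma~\ref{block} again, $n=0$ on $W_j$. On the other hand $n\ge1$ on $\G$. So $p(F)$ has non-zero intersection number with a path from $\G$ to $W_j$.

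Let $Z$ be a compact submanifold neighbourhood of $p(F)$ within distance one of it. By Gabai \cite[Corollary~6.18]{Ga}, the Thurston norm of a class is bounded by the complexity of any singular surface representing it. So $p(F)$ is homologous in $Z$ to an embedded surface that consists of spheres, tori and at most one component of genus two.

The spheres and tori bound elementary regions in $M$. Thus they are null-homologous and do not separate $\G$ from $W_j$. It follows that there is a component $\Sigma$ of genus two. It is null-homologous in $M$, because $p(F)$ is, and it separates $\G$ from $W_j$. Finally $|h-iD_1|\le2D_0+1$ on $\Sigma$. This gives the distance estimate, and it shows that $\Sigma$ misses $W_1$ and the initial path from $\G$ to $y_1$.
\end{proof}

Both $X$ and $Y$ are non-elementary. We show that both are handlebodies.

\begin{Proposition}\label{inside}
The manifold $X$ is a handlebody, and $\pi_1(\G)\to\pi_1(X)$ is an isomorphism.
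\end{Proposition}

\begin{proof}
Take a standard development with $S=X$ and with obstacle in $B(y_j,r_1)$, whose branch locus blocks $W_j$. We identify $X$ with the lift to $M'$ that contains the chosen lift of $\G$. By Proposition~\ref{core}(5) and Lemma~\ref{block}, the set $p(F)$ meets $W_j$, and so it lies in the interior of $Y$. Hence the component of the preimage of $X$ that contains $\widetilde\G$ lies in $C$ and is compact.

It follows that the image of $\pi_1(X)$ in $\pi_1(M')$ contains $H$ with finite index. This image is therefore free. As $H$ has rank two, Schreier's index formula shows that the image equals $H$.

In particular $\Sigma$ is compressible in $M'$. The complement of $X$ in $M'$ contains the other lift of $X$, so it is non-elementary. If $\Sigma$ compressed on that side, then the complement would be a handlebody by Lemma~\ref{side}. Then $\pi_1(X)$ would surject onto $\pi_1(M')$, whereas $H$ has infinite index. So $\Sigma$ compresses in $X$, and $X$ is a handlebody by Lemma~\ref{side}. The surjection $\pi_1(X)\to H$ between free groups of rank two is an isomorphism. So is $\pi_1(\G)\to H$, and the assertion follows.
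\end{proof}

\begin{Proposition}\label{outside}
The manifold $Y$ is a handlebody.
\end{Proposition}

\begin{proof}
By Lemma~\ref{side} we may suppose, for a contradiction, that $\Sigma$ is incompressible in $Y$. Since $X$ carries $\pi_1(M)$, we have $H_1(Y,\Sigma)=H_1(M,X)=0$. Thus $Y$ is not a twisted $I$--bundle.

Apply Lemma~\ref{cover} with $S=Y$ and with an obstacle in $B(y_1,r_1)$, so that $\Lambda$ blocks $W_1$. Put $X'=\pi^{-1}(X)$, and identify $Y$ and $\Sigma$ with one of their two lifts. We claim that $\partial X'$ is incompressible in $X'$. Otherwise the equivariant loop theorem gives a compressing disc for $\Sigma$ in $X$ that meets $\Lambda$ at most once. Its boundary lifts, so it misses $\Lambda$. The disc cuts $X$ into at most two solid tori. These cannot contain curves homotopic to three different closed geodesics of $M$, and the claim follows.

Thus $\Gamma=\pi_1(\Sigma)$ is a surface subgroup of $\pi_1(M')$. It is not a virtual fibre group, since $Y$ is not an $I$--bundle, and so it is quasiconvex. The corresponding cover of $M'$ is $\Sigma\times\mathbb R$, and $\Sigma$ lifts to a level. Let $N^+\cong\Sigma\times[0,\infty)$ be the half on the side of $Y$. We form
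\[
N=X\cup_\Sigma N^+ ,
\]
using the hyperbolic metric on $X$, and let $p\colon N\to M$ be the natural map. A large neighbourhood of the convex core of $\Gamma$ determines a compact convex deformation retract of $N$. By Proposition~\ref{inside}, the map $p$ is a development. It is a local isometry on $X$.

Let $C$ be the core of $N$ and $F=\partial C$. By Proposition~\ref{core}(5), $C$ meets a component $\widetilde W$ of $p^{-1}(W_1)$ that lies in $N^+$. Let $\widetilde X\subset N^+$ be the component of the preimage of $X'$ that contains $\widetilde W$. We claim that the image $\Gamma_0$ of $\pi_1(\widetilde X)$ has finite index in $\Gamma$. Recall that subgroups of infinite index in $\Gamma$ are free.

If $F$ misses $\widetilde W$, then $\widetilde W\subset C$ is a finite cover of $\pi^{-1}(W_1)$. By Lemma~\ref{block} the image of its fundamental group is not free, and the claim follows. If $F$ meets $\widetilde W$, then $p(F)$ misses $\Sigma$ by the distance estimate in Proposition~\ref{surface}. So $F\subset\widetilde X$. The surface $F$ separates $X$ from the end of $N^+$ and is therefore non-zero in $H_2(N^+)$. Hence $\pi_1(F)$ cannot have free image in $\Gamma$, and the claim follows again.

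Consider the Bass--Serre tree of the splitting of $M'$ along $\partial X'$. The group $\Gamma_0$ fixes the edge corresponding to $\Sigma$ and a vertex corresponding to $\widetilde X$. The segment between them passes through the adjacent vertex corresponding to $Y$. So the closed surface group $\Gamma_0$ preserves two different boundary planes of the universal cover of $Y$. The corresponding cover of $Y$ has two homologous closed boundary components, and so it is compact. Thus $\Gamma$ has finite index in $\pi_1(Y)$, and $Y$ is an $I$--bundle \cite[Chapter~10]{He}. Its boundary is connected, so it is twisted. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $(a,b)$ be any generating pair. By Propositions~\ref{inside} and~\ref{outside}, $M=X\cup_\Sigma Y$ is a Heegaard splitting of genus two and $(a,b)$ comes from a free basis of $\pi_1(X)$. So the pair is geometric and its inversion is hyperelliptic. Conversely, every splitting of genus two provides an inversion \cite{BH}.
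\end{proof}

\begin{proof}[Proof of Corollary~\ref{links}]
Let $M$ be the 2--fold branched cover. Killing the squares of the meridians gives an extension of $\pi_1(M)$ of degree two, generated by three involutions $t_1,t_2,t_3$. Then $\pi_1(M)$ is generated by $t_1t_2$ and $t_3t_2$, and conjugation by $t_2$ inverts both. By Theorem~\ref{main}, the covering involution induces the same outer automorphism as the hyperelliptic involution of a genus two splitting. By the orbifold theorem and Mostow rigidity the two involutions are conjugate. So $L$ has a 3--bridge presentation \cite{BH}. It has none with fewer bridges, since $M$ is hyperbolic.
\end{proof}

\end{document}
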